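# Simultaneous uniformization of parabolic foliations: the Kähler case and the Riemannian case

Claude

*Autonomous unpublished manuscript*

## §1. Results and history

Let $F$ be a two-dimensional foliation of a closed manifold, and let $g$ be a smooth metric on its leaves. A leaf is *parabolic* if its universal covering is conformally equivalent to $\mathbb C$. Such a leaf carries a complete flat metric $\phi g$, and the positive function $\phi$ is determined up to one constant factor per leaf.

The simultaneous uniformization problem of É. Ghys [10] asks whether these constants can be chosen so that $\phi$ is a regular function on the whole manifold. In general they cannot: Ghys found a holomorphic foliation by parabolic curves on a compact complex manifold for which $\phi$ cannot even be measurable. On the other hand, A. Glutsyuk [11] proved that $\phi$ can be chosen smooth for linear foliations of tori.

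Linear foliations are the simplest members of two large classes: holomorphic foliations of compact Kähler manifolds, and Riemannian foliations. We solve the problem for both classes.

**Definition 1.** A *foliation by curves* $F$ on a compact connected Kähler manifold $X$ is given by a holomorphic line bundle $T_F$ and a morphism $T_F\to TX$ that is injective outside an analytic set $\operatorname{Sing}F$ of codimension at least 2. Its leaves are taken in $X^0=X\setminus\operatorname{Sing}F$. The dual of $T_F$ is denoted by $K_F$. We call $F$ a *foliation by rational curves* if every leaf outside a pluripolar set lies in a rational curve.

M. Brunella [6] completes the leaves by adding certain singular points. This affects only a pluripolar set of leaves, and none if $F$ is nonsingular. He proves that there are three possibilities:

- all the completed leaves are uniformized by the sphere;
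- all of them are uniformized by $\mathbb C$;
- outside a pluripolar set they are uniformized by the disc.

In the second case $F$ is called *parabolic*.

**Definition 2.** A singular Hermitian metric $\|\cdot\|$ on $T_F$ has *plurisubharmonic variation* if $\log\|e\|$ is plurisubharmonic and not identically $-\infty$ for every local nonvanishing holomorphic section $e$. Its *curvature current* $dd^c\log\|e\|$ is then closed and positive and represents $c_1(K_F)$. A current is *invariant* if in each flow box it is pulled back from a transversal.

**Theorem 1.** *Let $F$ be a parabolic foliation by curves on a compact connected Kähler manifold, and suppose that it is not a foliation by rational curves. Then $T_F$ has a singular metric with plurisubharmonic variation that is flat and complete on every leaf outside a saturated pluripolar set. The curvature current of this metric is invariant.*

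Section 2 contains the proof. The dimension of $X$ and the singularities of $F$ are arbitrary.

**Remark 1.** Thus for any Hermitian metric $g$ the function $\phi$ can be chosen with $\log\phi\in L^1$, and bounded if $F$ is nonsingular. For parabolic foliations by rational curves a Lebesgue measurable $\phi$ also exists (Remark 2). So there is no example like that of Ghys on a Kähler manifold.

In the third of the cases above, Brunella [4, 6] proved that the leafwise Poincaré metric has plurisubharmonic variation. Theorem 1 supplies the missing case of the following uniformization theorem.

**Corollary 1.** *Let $F$ be any foliation by curves on a compact connected Kähler manifold, other than a foliation by rational curves. Then $T_F$ has a singular metric with plurisubharmonic variation that is complete and of one constant curvature, $-1$ or $0$, on all leaves outside a pluripolar set.*

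**Corollary 2.** *Under the assumptions of Theorem 1, $c_1(K_F)$ contains an invariant closed positive current. If $F$ has no nonzero invariant closed positive $(1,1)$-current, then $T_F$ is unitary flat and the metric of Theorem 1 is real analytic.*

The exceptional set in Theorem 1 cannot be removed, even for nonsingular foliations of projective surfaces.

**Example 1.** On the product of $\mathbb P^1$ and an elliptic curve, with coordinates $(x,y)$, consider the foliation $dy=(1+1/x)\,dx$. It is nonsingular. The fibers over $0$ and $\infty$ are leaves, and the other leaves are uniformized by $z\mapsto(e^z,\,e^z+z+c)$. The speed of this map is unbounded, so no continuous positive $\phi$ exists. The metric $|dx/x|^2$ has the properties stated in Theorem 1 and vanishes on the leaf $x=\infty$.

We now turn to smooth foliations.

**Definition 3.** A foliation is *Riemannian* if its normal bundle has a smooth metric invariant under holonomy.

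**Theorem 2.** *Let $F$ be a two-dimensional Riemannian foliation of a closed connected manifold $M$, of any codimension, having a parabolic leaf. For every $C^\infty$ metric $g$ on the leaves there is a $C^\infty$ function $\phi:M\to\mathbb R_+$ such that $\phi g$ is flat on every leaf.*

The proof occupies Section 3.

Ghys also asked whether, once a foliation has one smooth leafwise flat metric, every leafwise conformal class contains one (see [11]). Theorem 2 answers this for Riemannian foliations, without assuming the first flat metric. The Riemannian hypothesis cannot be replaced by minimality.

**Theorem 3.** *There are a real analytic locally free action of $\mathbb R^2$ on a five-dimensional nilmanifold, with all orbits dense, and a real analytic family of leafwise metrics $g_s$, $|s|<\frac13$, with the following properties. The metric $g_0$ is flat, and for almost every $s$ no positive $C^\infty$ function $\phi$ makes $\phi g_s$ flat.*

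This example is constructed in Section 4.

For compact laminations with hyperbolic leaves, A. Candel [7] proved that the Poincaré metric is continuous. In the parabolic case Ghys [10] obtained conformal metrics with arbitrarily small curvature, and treated linear foliations of $\mathbb T^3$ under an arithmetic condition. Glutsyuk [11, 12] removed that condition in all dimensions; the $C^\infty$ case of his theorem is contained in Theorem 2. In [12] he also gave counterexamples to the last question of Ghys, which have compact leaves. Brunella [5, 6] proved that $K_F$ is pseudoeffective under the assumptions of Theorem 1. To our knowledge, the existence of a metric flat on the leaves, or of an invariant current in $c_1(K_F)$, was not known.

The proofs of Theorems 1 and 2 have a common starting point. In the uniformization of a leaf, take the disc of large area $p$ around a point and use its size as the unit of length at that point. The resulting metrics become flat as $p\to\infty$. The difficulty is to prevent them from degenerating after a single global normalization. In the Kähler case this is done by plurisubharmonicity, and in the Riemannian case by quasiconformal estimates and mass transport.

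Several tools are borrowed. The skew flow of Section 2 is Brunella's, and it also underlies his proof of pseudoeffectivity. Passing to a limit of normalized growth functions is modelled on Lelong's indicator of an entire function [15]. Subsection 3.3 adapts the solution of the Beltrami equation by a unitary operator in [11], which has a well-known counterpart in stochastic homogenization. Vector fields preserving a Riemannian foliation were used to prove transverse regularity by Álvarez López and Kordyukov [1].

## §2. Foliations on Kähler manifolds. Proof of Theorem 1

### 2.1. Plan of the proof

Let $\omega$ be a Kähler form, $n=\dim X$, and $dd^c=\frac i\pi\partial\bar\partial$. Let $E$ be the total space of $T_F$ over $X^0$. We use the following result.

**Theorem A** (Brunella [6, Sections 4 and 8]). *If $F$ is parabolic, there is a meromorphic map $\Pi:E\dashrightarrow X$, the skew flow, which is holomorphic near the zero section and has the following properties. For $v\in E_x\setminus0$ the curve $f_v(z)=\Pi(zv)$ is tangent to $F$, with $f_v(0)=x$ and $f_v'(0)=v$. The points $x$ whose fiber meets the indeterminacy set of $\Pi$ form a saturated set $Z$. For $x\notin Z$, the map $f_v$ is a universal covering of the leaf through $x$.*

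The indeterminacy set has dimension at most $n-1$, so $Z$ is pluripolar. For $x\notin Z$ put $\nu_v=f_v^*\omega$. If $\nu_v(\mathbb C)=\infty$, let $D_p(v)$ be the disc centered at $0$ of $\nu_v$-measure $p$, and put
$$\ell_p(v)=-\frac1p\int_{D_p(v)}\log|z|\,d\nu_v(z).\tag1$$

Theorem 1 follows from two lemmas. The first controls $\ell_p$ across the leaves, and the second along them.

**Lemma 1.** *The set of $x\notin Z$ with $\nu_v(\mathbb C)<\infty$ is pluripolar. For each $p\in\mathbb N$ the function (1) extends to the complement of the zero section in $E$ so that*
$$\ell_p(\lambda v)=\ell_p(v)+\log|\lambda|,\qquad \lambda\in\mathbb C^*,$$
*and, for every local nonvanishing holomorphic section $e$, the function $\ell_p(e)$ is quasi-plurisubharmonic with $dd^c\ell_p(e)\ge-\omega/p$.*

**Lemma 2.** *Let $\nu$ be a measure on $\mathbb C$ with continuous positive density and infinite mass. Let $D_p(a)$ be the disc centered at $a$ of measure $p$, and put*
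$$\ell_p(a)=-\frac1p\int_{D_p(a)}\log|z-a|\,d\nu(z).$$
*Then $\ell_p(a)-\ell_p(b)\to0$ as $p\to\infty$, for all $a,b\in\mathbb C$.*

The lemmas are proved in Subsections 2.2 and 2.3. We first deduce the theorem.

Fix a smooth Hermitian metric $|\cdot|_0$ on $T_F$, and let $\theta$ be the smooth form locally equal to $dd^c\log|e|_0$. By Lemma 1, $u_p=\ell_p(v)-\log|v|_0$ is a function on $X^0$, and
$$dd^cu_p\ge-\theta-\omega/p.$$
Plurisubharmonic functions extend across analytic sets of codimension at least 2, so $u_p$ extends to $X$ with the same inequality.

Put $c_p=\max_Xu_p$. The functions $u_p-c_p$ have maximum $0$ and a common lower bound on $dd^c$. Hence they form a relatively compact subset of $L^1(X)$ [13]. A subsequence converges in $L^1$ and almost everywhere to a quasi-plurisubharmonic function $u$ with $dd^cu\ge-\theta$. The metric
$$\|v\|=e^{u}|v|_0$$
therefore has plurisubharmonic variation. We show that it is the required metric.

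Let $\Sigma$ be a small transversal in $X^0$, and let $e$ be a nonvanishing holomorphic section of $T_F$ along $\Sigma$. For $s\in\Sigma$ and small $a\in\mathbb C$, the map $(s,a)\mapsto\Pi(a\,e(s))$ is a holomorphic chart of a flow box. Let $V$ be the vector field $\partial/\partial a$ in this chart. The function $W=\log\|V\|$ is plurisubharmonic, and it is the limit almost everywhere of $\ell_p(V)-c_p$ along our subsequence.

For almost every $s$, the map $f=f_{e(s)}$ is a universal covering of a leaf and has infinite area. We have $V(s,a)=f'(a)$ and
$$f_{V(s,a)}(z)=f(a+z),$$
since both sides are universal coverings of the same leaf with the same 1-jet at $0$. By (1) and Lemma 2, applied to $\nu=f^*\omega$,
$$\ell_p(V(s,a))-\ell_p(V(s,b))\to0 .$$
The constants $c_p$ cancel in this difference. So $W(s,a)=W(s,b)$ for almost all $(s,a,b)$, and $W$ is independent of $a$ as a distribution. Two plurisubharmonic functions that agree almost everywhere are equal. Applying this to $W$ and its translates in $a$, we find that $W$ depends only on $s$, at every point.

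Consequently the curvature current $dd^cW$ is invariant, and the pluripolar set $Z'=X^0\cap\{u=-\infty\}$ is saturated. Let $f:\mathbb C\to L$ be a universal covering of a leaf outside $Z\cup Z'$. Using a chart with $e(s)=f'(z)$, we see that $\|f'\|$ is constant near each point $z$. Thus $f$ pulls our metric back to a positive constant multiple of $|dz|^2$, which is flat and complete. This gives Theorem 1.

Corollary 1 follows by combining this with Brunella's theorem on the Poincaré metric. For Corollary 2, note that if the curvature current is zero, then $\log\|e\|$ is pluriharmonic.

### 2.2. Legendre transform of the characteristic function. Proof of Lemma 1

Let $B\subset X^0$ be a coordinate ball, and identify $E|_B$ with $B\times\mathbb C$ by a section $e$. The pullback $\Pi^*\omega$ is a closed positive $(1,1)$-current on this contractible Stein manifold. Hence $\Pi^*\omega=dd^cG$ for a plurisubharmonic function $G$, which is smooth off the indeterminacy set. In particular $G(x,0)$ is smooth and $dd^cG(\cdot,0)=\omega$.

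For $v=(x,\zeta)$ with $\zeta\ne0$, define
$$T(v,r)=\frac1{2\pi}\int_0^{2\pi}G(x,re^{i\alpha}\zeta)\,d\alpha-G(x,0),\qquad \ell_p(v)=\inf_{r>0}\Big(\frac{T(v,r)}p-\log r\Big).\tag2$$
Adding a pluriharmonic function to $G$ does not change $T$. So (2) defines $\ell_p$ globally, and the homogeneity in $v$ is clear.

The function
$$(x,\tau)\mapsto\frac1{2\pi p}\int_0^{2\pi}G(x,e^{\tau+i\alpha})\,d\alpha-\operatorname{Re}\tau$$
is plurisubharmonic on $B\times\mathbb C$ and independent of $\operatorname{Im}\tau$. By Kiselman's minimum principle [14], its infimum over $\tau$ is plurisubharmonic on $B$ or identically $-\infty$. This infimum equals $\ell_p(e(x))+G(x,0)/p$.

For $x\notin Z$, Jensen's formula gives
$$T(v,r)=\int\log^+\frac r{|z|}\,d\nu_v(z),\qquad \frac{\partial T}{\partial\log r}=\nu_v(\{|z|<r\}).$$
If $\nu_v(\mathbb C)=\infty$, the infimum in (2) is therefore attained when $r$ is the radius of $D_p(v)$, and it equals (1). If $\nu_v(\mathbb C)<p$, the infimum is $-\infty$.

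An entire curve of finite area in a compact Kähler manifold extends to $\mathbb P^1$. Since $F$ is not a foliation by rational curves, some $x\notin Z$ has $\nu_v(\mathbb C)=\infty$, and $\ell_p$ is finite there. As $X^0$ is connected, $\ell_p(e)$ is not identically $-\infty$ on any ball. So it is quasi-plurisubharmonic with $dd^c\ell_p(e)\ge-\omega/p$. The points with $\nu_v(\mathbb C)<\infty$ lie in the union of the polar sets of the $\ell_p$, $p\in\mathbb N$, which is pluripolar. ∎

### 2.3. Change of the base point. Proof of Lemma 2

Among the sets $A$ with $\nu(A)=p$, the disc $D_p(a)$ maximizes $-\int_A\log|z-a|\,d\nu$. Taking $A=D_p(b)$, we get for every $R>|a|+|b|$
$$\ell_p(b)-\ell_p(a)\le\frac1p\int_{D_p(b)}\log\Big|\frac{z-a}{z-b}\Big|\,d\nu\le\frac1p\int_{|z|<R}\Big|\log\Big|\frac{z-a}{z-b}\Big|\Big|\,d\nu+\sup_{|z|\ge R}\Big|\log\Big|\frac{z-a}{z-b}\Big|\Big|.$$
The integral on the right is finite and independent of $p$. Let $p\to\infty$ and then $R\to\infty$. This gives $\limsup(\ell_p(b)-\ell_p(a))\le0$, and we may exchange $a$ and $b$. ∎

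**Remark 2.** For a parabolic foliation by rational curves, plurisubharmonic variation can be impossible: the pencil of lines in $\mathbb P^2$ has $K_F=\mathcal O(-1)$. But outside a pluripolar set, each $f_v$ is then a rational function of $z$ or of an exponential $e^{cz}$. So $\|v\|=\sup_z|f_v'(z)|_\omega$ is finite. This metric is measurable, and it is flat and complete on these leaves.

## §3. Riemannian foliations. Proof of Theorem 2

### 3.1. Plan of the proof

The metric $e^{2u}g$ is flat exactly when
$$\Delta_gu=K_g,\tag3$$
where $\Delta_g$ and $K_g$ are the leafwise Laplacian and Gaussian curvature. We use the following structure theorem.

**Theorem B** (Molino [16, Chapters 4 and 5]). *A Riemannian foliation of codimension $q$ lifts to an $O(q)$-invariant foliation of the bundle of transverse orthonormal frames. The lifted leaves cover the original ones. The lifted foliation is transversally parallelizable, that is, its normal bundle has a global frame invariant under holonomy.*

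*For a transversally parallelizable foliation of a closed connected manifold, the leaf closures are the fibers of a smooth fibration. On each fiber the foliation is a Lie foliation, whose holonomy is modelled on the left translations by a dense subgroup of a Lie group.*

Equation (3) is linear, so its solutions can be averaged over a compact group of symmetries. Passing to the frame bundle and to a double cover, and treating each component separately, we may assume that $F$ is oriented and transversally parallelizable.

The vector fields whose flows preserve $F$ then span $TM$. These flows act transitively and are bi-Lipschitz along the leaves. Hence the universal coverings of all leaves are quasiconformally equivalent, and all leaves are parabolic. The flows also permute the leaf closures, so they give local trivializations of the fibration that preserve $F$.

Fix a fiber $N$. On it, $F$ has a smooth invariant transverse volume $\tau$. The foliation on $N$ is ergodic, because a measurable function invariant under a dense group of translations is constant almost everywhere.

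Choose vector fields $Y_1,\dots,Y_k$ on $N$ that span $TN$ and whose flows preserve $F$. For $t\in\mathbb R^k$ let $\Theta_t$ be the time-one map of $\sum t_iY_i$. For small $t$ and every $x$, the map $t\mapsto\Theta_t(x)$ is a submersion. Since the leaves are dense, $\Theta_t^*\tau=c(t)\tau$, where $c(t)>0$ is constant on $N$ and smooth in $t$.

For a leafwise metric $g$ on $N$, let $m_g$ be the product of the leafwise area and $\tau$.

**Definition 4.** A *flat density* of $g$ is a measurable function $w>0$ on $N$ such that $\int w^2dm_g=1$ and $w^2g$ is flat and complete on almost every leaf.

By ergodicity, a flat density is unique up to a null set.

**Lemma 3.** *Every smooth leafwise metric on $N$ has a flat density.*

**Lemma 4.** *Let $g_\sigma$ be a $C^\infty$ family of leafwise metrics on $N$, with $\sigma\in\mathbb R^l$ near $0$. Let $w_\sigma$ be their flat densities. Then $\sigma\mapsto w_\sigma^2$ is a $C^\infty$ map from a neighborhood of $0$ to $L^1(N)$.*

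These lemmas are proved in Subsections 3.2 and 3.3. We need one more fact. For $x\in N$ let $f_x:\mathbb C\to L_x$ be a conformal, orientation preserving universal covering of the leaf, with $f_x(0)=x$ and $|f_x'(0)|_g=1$. It is unique up to a rotation of $\mathbb C$.

**Proposition 1.** *If $x_j\to x$, then after suitable rotations $f_{x_j}\to f_x$ in $C^1$ on compact sets.*

*Proof.* Write $x_j=\Theta_{t_j}(x)$ with $t_j\to0$. Define $\psi_j:\mathbb C\to\mathbb C$ by $f_{x_j}\circ\psi_j=\Theta_{t_j}\circ f_x$ and $\psi_j(0)=0$, and choose the rotations so that $\psi_j(1)>0$.

The Beltrami coefficients of the $\psi_j$ tend to $0$ uniformly, and with all derivatives on compact sets. Hence $\psi_j/\psi_j(1)$ tends to the identity in $C^1$ on compact sets [2]. Also $\|D\psi_j(0)\|\to1$, so $\psi_j(1)\to1$. Thus $f_{x_j}=\Theta_{t_j}\circ f_x\circ\psi_j^{-1}\to f_x$. ∎

We now deduce Theorem 2. Identify a neighborhood of $N$ with $N\times B$, where $B$ is a ball, preserving $F$. Then $g$ becomes a smooth family of metrics $g_s$ on $N$, $s\in B$. Let $w_s$ be their flat densities.

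The flat density of $\Theta_t^*g_s$ is $c(t)^{1/2}\,w_s\circ\Theta_t$. Lemma 4, with $\sigma=(t,s)$, shows that
$$(t,s)\mapsto w_s^2\circ\Theta_t$$
is a $C^\infty$ map to $L^1(N)$ near $(0,0)$. Differentiate in $s$, and in $t$ at $t=0$. We find that all the distributions $(\sum t_iY_i)^j\,\partial_s^\beta w_s^2$ belong to $L^1(N)$ and depend continuously on $s$.

The $Y_i$ span $TN$. By polarization and induction on the order, every differential operator on $N$ is a finite combination, with smooth coefficients, of the powers $(\sum t_iY_i)^j$. So all derivatives of $w_s(x)^2$ in $(x,s)$ are locally integrable near $N\times\{0\}$. By the Sobolev embedding theorem, this function has a $C^\infty$ representative.

It remains to see that this representative has no zeros. Fix $s$, and take the coverings $f_x$ for the metric $g_s$. The identity
$$w_s(f_x(z))\,|f_x'(z)|_{g_s}=w_s(x),\qquad z\in\mathbb C,$$
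holds for almost every $x$. By Proposition 1 it holds for every $x$. Hence the zero set of $w_s$ is closed and saturated. The leaves are dense in $N$ and $w_s\not\equiv0$, so this set is empty.

Thus $\log w_s(x)$ is a smooth solution of (3) near $N$. Glue these solutions by a partition of unity on the base of the fibration. The partition is constant along the leaves, so the result solves (3) on $M$. This gives Theorem 2.

### 3.2. Compactness of the approximate metrics. Proof of Lemma 3

Write $m=m_g$, and let $\|\cdot\|$ be the norm of $L^2(N,m)$. The universal coverings of the leaves are noncompact and have bounded geometry, so their area is infinite. Let $r_p(x)$ be the radius of the disc centered at $0$ that has area $p$ for $f_x^*g$. Put
$$w_p=1/r_p .$$
By Proposition 1 this function is continuous in $(p,x)$, and it decreases in $p$.

On the universal covering of a leaf, choose a uniformizing coordinate $z$ and write $g=\rho^2|dz|^2$. Let $\nu$ be the area measure of $g$. Let $R_p(z)$ be the Euclidean radius of the disc centered at $z$ of $\nu$-measure $p$. Then $r_p=\rho R_p$, and
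$$w_p^2\,g=\frac{|dz|^2}{R_p(z)^2},\qquad |R_p(y)-R_p(z)|\le|y-z|.\tag4$$
The inequality holds because the disc of radius $R_p(z)+|y-z|$ about $y$ contains the disc of radius $R_p(z)$ about $z$.

Lemma 3 reduces to the following statement.

**Proposition 2.** *There is a sequence $p_j\to\infty$ such that the functions $w_{p_j}/\|w_{p_j}\|$ form a relatively compact subset of $L^2(N,m)$.*

Indeed, a subsequence then converges in $L^2$ and almost everywhere to some $w\ge0$ with $\|w\|=1$. Since $R_p(z)\to\infty$, (4) gives $R_p(y)/R_p(z)\to1$ for all $y,z$. Hence on almost every leaf $w\rho$ is almost everywhere equal to a constant. By ergodicity this constant is positive on almost every leaf. After a change on a null set, $w$ is a flat density.

*Proof of Proposition 2.* We use the mass transport principle, which expresses the invariance of $\tau$ [8]. Let $k(y,z)\ge0$ be a Borel function of pairs of points in the universal covering of a leaf, invariant under deck transformations. Then
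$$\int_N\Big(\int k(y,z)\,d\nu(z)\Big)dm(y)=\int_N\Big(\int k(y,z)\,d\nu(y)\Big)dm(z).\tag5$$
To check it, divide the space of pairs into countably many pieces, each contained in a set of the form transversal × plaque × plaque. Then apply Fubini's theorem to each piece.

*Step 1: choice of $p_j$.* Put $I(p)=\|w_p\|^2$. Apply (5) to
$$k(y,z)=w_p(z)^2\,\mathbf 1\{|y-z|<R_p(z)\}.$$
Its integral in $y$ is $p\,w_p(z)^2$. If $|y-z|<\frac12R_p(y)$, then $|y-z|<R_p(z)<\frac32R_p(y)$ by (4). Since $w_p^2\,d\nu$ is Euclidean area divided by $R_p^2$, the integral in $z$ is at least $\pi/9$. Hence
$$p\,I(p)\ge\frac\pi9\,m(N).$$
In particular $p^2I(p)\to\infty$. Let $p_j$ be a minimum point of $p^2I(p)$ on $[j,\infty)$. Then
$$\|w_{\lambda p_j}\|\ge\lambda^{-1}\|w_{p_j}\|\qquad\text{for all }\lambda\ge1.\tag6$$

*Step 2: a one-sided estimate.* Suppose that $\Theta=\Theta_t$ is $e^\delta$-bi-Lipschitz along the leaves. Put $p'=e^{2\delta}p$. We claim that
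$$\big\|(w_{p'}-e^\delta\,w_p\circ\Theta)_+\big\|\le\varepsilon(\delta)\,\|w_{p'}\|,\tag7$$
where $\varepsilon(\delta)\to0$ as $\delta\to0$, independently of $p$.

In uniformizing coordinates, $\Theta$ lifts to an $e^{2\delta}$-quasiconformal diffeomorphism $\psi$ of $\mathbb C$. Denote quantities on the target leaf by a tilde, and write $R=R_{p'}$. Put
$$\Lambda(z)=\max_{|y-z|\le R(z)}|\psi(y)-\psi(z)|,\qquad Q(z)=\frac{\|D\psi(z)\|\,R(z)}{\Lambda(z)}.$$
The quantity $Q$ does not depend on the choice of coordinates, so it is a function on $N$.

The image under $\psi$ of the disc $|y-z|\le R(z)$ has $\tilde\nu$-measure at least $p$. So $\tilde R_p(\psi(z))\le\Lambda(z)$. Moreover $\tilde\rho(\psi(z))\|D\psi(z)\|\le e^\delta\rho(z)$. These two inequalities give
$$e^\delta\,w_p\circ\Theta\ge Q\,w_{p'}.\tag8$$

Let $D_y$ be the disc $|z-y|<\frac12R(y)$. We show that the Euclidean mean of $(1-Q)^2$ over $D_y$ is at most $\eta(\delta)$, where $\eta(\delta)\to0$ depends only on $\delta$.

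Choose the coordinates so that $D_y$ is the unit disc $D$, $\psi(0)=0$ and $\psi(1)=1$. Then $1\le R\le3$ on $D$. Along any sequence of such normalized maps with $\delta\to0$, we have $\psi\to\mathrm{id}$ uniformly on compact sets [2]. Thus $\Lambda/R\to1$ uniformly on $D$. Also
$$\int_D|\partial\psi|^2\le e^{2\delta}\operatorname{area}\psi(D)\to\pi,$$
and $\partial\psi\to1$ weakly in $L^2(D)$. So this convergence is strong. Therefore $\|D\psi\|=|\partial\psi|+|\bar\partial\psi|\to1$ in $L^2(D)$, and $Q\to1$ in $L^2(D)$, as required.

Now apply (5) to
$$k(y,z)=w_{p'}(y)^2\,w_{p'}(z)^2\,(1-Q(z))^2\,\mathbf 1\{z\in D_y\}.$$
Since $R\ge\frac12R(y)$ on $D_y$, the integral in $z$ is at most $\pi\eta(\delta)\,w_{p'}(y)^2$. If $|y-z|<\frac13R(z)$, then $z\in D_y$ and $R(y)<\frac43R(z)$. So the integral in $y$ is at least $\frac\pi{16}w_{p'}(z)^2(1-Q(z))^2$. Hence
$$\|(1-Q)w_{p'}\|^2\le16\,\eta(\delta)\,\|w_{p'}\|^2.$$
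Together with (8), this yields (7).

*Step 3: equicontinuity.* Let $p=p_j$ and $t\to0$. We can take $\delta=O(|t|)$. Below, $o(1)$ is uniform in $j$. Put
$$a=e^\delta\,w_p\circ\Theta_t,\qquad b=\min(a,w_{p'}).$$
The Jacobian of $\Theta_t$ tends to 1 uniformly, so $\|a\|\le(1+o(1))\|w_p\|$. By (7) and (6), $\|b\|\ge(1-o(1))\|w_p\|$.

We have $0\le b\le a$ and $0\le b\le w_p$. Therefore
$$\|a-b\|^2\le\|a\|^2-\|b\|^2,\qquad\|w_p-b\|^2\le\|w_p\|^2-\|b\|^2.$$
It follows that the functions $v_j=w_{p_j}/\|w_{p_j}\|$ satisfy
$$\sup_j\|v_j\circ\Theta_t-v_j\|\to0\qquad\text{as }t\to0.\tag9$$

Let $\chi$ be a smooth probability density on $\mathbb R^k$ with small support around $0$. Since $t\mapsto\Theta_t(x)$ is a submersion, the operator $v\mapsto\int\chi(t)\,v\circ\Theta_t\,dt$ has a smooth kernel and is compact. By (9), a suitable $\chi$ makes it move all the $v_j$ by less than any given amount. So the set $\{v_j\}$ is totally bounded. This establishes Proposition 2 and Lemma 3. ∎

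### 3.3. The Beltrami equation along an action. Proof of Lemma 4

Let $T_a$, $a\in\mathbb C$, be a measurable action of $\mathbb C$ on a space $P$ that preserves a finite measure. By the spectral theorem, the unitary operators $U_ah=h\circ T_a$ have the form
$$U_a=\int e^{i\operatorname{Re}(\bar\kappa a)}\,d\mathcal E(\kappa),\qquad\kappa\in\mathbb C.$$
Define
$$S=\int_{\kappa\ne0}\frac{\bar\kappa}\kappa\,d\mathcal E(\kappa).$$
Then $\|S\|\le1$, and the range of $S$ is orthogonal to the constants. For $\mu\in L^\infty(P)$ we write $S\circ\mu$ for the operator $h\mapsto S(\mu h)$.

**Proposition 3.** *Let $\|\mu\|_\infty<\frac13$ and $H=(1-S\circ\mu)^{-1}1\in L^2(P)$. Then $H$ has mean value 1. For almost every $\xi\in P$,*
$$H(T_a\xi)\,\big(da+\mu(T_a\xi)\,d\bar a\big)=C\,d\psi,$$
*where $C$ is a constant and $\psi$ is a quasiconformal homeomorphism of $\mathbb C$ with Beltrami coefficient $\mu(T_a\xi)$. Both depend on $\xi$.*

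*Proof.* We have $H=1+S(\mu H)$, which gives the mean value. The operators $\partial/\partial a$ and $\partial/\partial\bar a$ correspond to the multipliers $i\bar\kappa/2$ and $i\kappa/2$. Testing against a countable dense family of test functions on $\mathbb C$, we obtain $\bar\partial H=\partial(\mu H)$ in the sense of distributions on almost every orbit.

So the form in the statement is the differential of a $W^{1,2}_{\rm loc}$ solution of the Beltrami equation with coefficient $\mu(T_a\xi)$. Such a solution equals $A\circ\psi$ with $A$ entire [2].

The map $\psi$ is $K$-quasiconformal with $K<2$. For large $r$, the set $\psi^{-1}\{|\zeta|<r\}$ lies in a disc of radius $O(r^K)$. By the pointwise ergodic theorem, the means of $|H(T_a\xi)|^2$ over large discs centered at $0$ are bounded for almost every $\xi$. The Jacobian of $A\circ\psi$ is at most $|H|^2$, so
$$\int_{|\zeta|<r}|A'|^2=O(r^{2K})=o(r^4).$$
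Hence $A'$ is constant. ∎

To prove Lemma 4, put $g=g_0$ and $w=w_0$. Let $P$ be the circle bundle of $g$-unit vectors tangent to the leaves. We discard the null set of leaves on which $w^2g$ is not flat and complete.

For $\xi\in P_x$, let $f_\xi:\mathbb C\to L_x$ be the holomorphic covering that is locally isometric for $w^2g$ and has $f_\xi'(0)=\xi/w(x)$. Define
$$T_a\xi=f_\xi'(a)/|f_\xi'(a)|_g.$$
This is an action of $\mathbb C$, and it is measurable by Proposition 1. It moves points along the leaves and preserves flat area and angles. Since $\tau$ is invariant, it preserves the product of $w^2m_g$ and the angular measure, which is finite.

Define $\gamma_\sigma>0$ and $\mu_\sigma$ by
$$|\zeta\xi|^2_{g_\sigma}=\gamma_\sigma\,|\zeta+\mu_\sigma(\xi)\bar\zeta|^2,\qquad\zeta\in\mathbb C,\quad|\mu_\sigma|<1.$$
Here $\gamma_\sigma$ is a function on $N$ and $\mu_\sigma$ is a function on $P$. Both are smooth in all variables, and $\mu_0=0$. For small $\sigma$, the function
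$$H_\sigma=(1-S\circ\mu_\sigma)^{-1}1$$
therefore depends smoothly on $\sigma$ as an element of $L^2(P)$.

Let $\mathcal Rh(\xi)=h(e^{i\alpha}\xi)$. From $T_a(e^{i\alpha}\xi)=e^{i\alpha}T_{e^{i\alpha}a}\xi$ we get $\mathcal RS\mathcal R^{-1}=e^{2i\alpha}S$. Also $\mathcal R\mu_\sigma=e^{-2i\alpha}\mu_\sigma$. So $S\circ\mu_\sigma$ commutes with $\mathcal R$, and $H_\sigma$ is a function on $N$.

We have $f_\xi^*g_\sigma=\gamma_\sigma w^{-2}|da+\mu_\sigma d\bar a|^2$. By Proposition 3, the metric
$$\gamma_\sigma^{-1}\,w^2\,|H_\sigma|^2\,g_\sigma$$
is, on almost every leaf, either zero or flat and complete. Since $H_\sigma\ne0$ and $F$ is ergodic, the second alternative holds on almost every leaf.

Thus $w_\sigma^2$ is the function $\gamma_\sigma^{-1}w^2|H_\sigma|^2$ divided by its integral against $m_{g_\sigma}$. This function is smooth in $\sigma$ with values in $L^1(N)$, and its integral is smooth and positive. Lemma 4 follows, and with it Theorem 2. ∎

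## §4. A minimal foliation without smooth uniformization. Proof of Theorem 3

Let $\mathcal H$ be the five-dimensional Heisenberg group built on $\mathbb R^4$ with the form $dx_1\wedge dy_1+dx_2\wedge dy_2$. Let $N=\Gamma\backslash\mathcal H$, where $\Gamma$ is the standard lattice. Take left-invariant vector fields $X_1,X_2$ projecting to
$$\partial_{x_1}+\sqrt2\,\partial_{y_1},\qquad\partial_{x_2}+\sqrt3\,\partial_{y_2}.$$
These vectors span a Lagrangian plane, so $X_1$ and $X_2$ commute. They generate a locally free action $T_a$, $a=a_1+ia_2$, which preserves Haar measure. A generic linear combination of them projects to a minimal flow on $\mathbb T^4$. By Green's theorem [3], the action is minimal and ergodic. Let $S$ be its operator from Subsection 3.3.

Choose an irreducible subspace $\mathcal V\subset L^2(N)$ on which the center acts nontrivially. By the Stone–von Neumann theorem [9], it can be identified with $L^2(\mathbb R^2)$ so that $X_j$ acts as multiplication by $i\kappa_j$. The smooth functions in $\mathcal V$ correspond to the Schwartz functions.

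Let $\mu\in\mathcal V$ correspond to a Gaussian $c\,e^{-|\kappa|^2}$, $c>0$. It is an analytic vector, hence a real analytic function on $N$. Choose $c$ so that $|\mu|\le1$.

The function $S\mu$ corresponds to $c\,(\bar\kappa/\kappa)\,e^{-|\kappa|^2}$, which is discontinuous at $0$. So $S\mu$ is not smooth. Its complex conjugate has the opposite central character and is orthogonal to $\mathcal V$. The projection onto $\mathcal V$ preserves smoothness. Therefore
$$S\mu+\overline{S\mu}\notin C^\infty(N).\tag10$$

For real $s$ with $|s|<\frac13$, put
$$g_s=|da+s\mu\,d\bar a|^2.$$
For complex $s$ with $|s|<\frac13$, put
$$H_s=(1-s\,S\circ\mu)^{-1}1,\qquad B(s)=H_s\,\overline{H_{\bar s}}.$$
The map $B$ is holomorphic with values in $L^1(N)$, and $B'(0)=S\mu+\overline{S\mu}$.

For real $s$, Proposition 3 and ergodicity show that $B(s)g_s$ is flat and complete on almost every leaf. If $\phi g_s$ is flat for a smooth positive $\phi$, then $\phi/B(s)$ is constant on almost every leaf, and hence almost everywhere. So $B(s)$ is smooth for such $s$.

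Suppose that the set $\mathcal S$ of these parameters is not null. Then it is not polar in $\mathbb C$. Let $e_k$ be an orthonormal basis of eigenfunctions of a Riemannian Laplacian on $N$, ordered by eigenvalue. The norms $\|e_k\|_\infty$ grow at most polynomially in $k$. An integrable function is smooth exactly when its coefficients in this basis decay faster than every power of $k$. Consider
$$v_k(s)=\frac{\log|\langle B(s),e_k\rangle|}{\log k},\qquad k\ge2.$$
These functions are subharmonic or identically $-\infty$. They are locally uniformly bounded above, and they tend to $-\infty$ on $\mathcal S$.

Such a sequence either tends to $-\infty$ uniformly on compact sets, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $v\not\equiv-\infty$. In the second case the upper limit of the subsequence equals $v$ outside a polar set [13]. It would then be finite at some point of $\mathcal S$, which is impossible.

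So $v_k\to-\infty$ uniformly near $0$. By Cauchy's inequality, $\langle B'(0),e_k\rangle$ decays faster than every power of $k$. Thus $B'(0)$ is smooth, contrary to (10). Hence $\mathcal S$ has measure zero. ∎
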